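\documentclass{amsart}
\usepackage{amssymb}
\usepackage{tikz}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CH}{\mathcal{C}_{\mathrm{Horn}}}
\newcommand{\Sie}{\mathcal{S}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bJ}{\mathbf{J}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The constructive Horn problem and planar networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Horn's inequalities decide whether there are Hermitian matrices with prescribed eigenvalues and sum zero. They also decide whether there are matrices with prescribed singular values and product one. They do not say how to find the matrices.

We give a deterministic algorithm that finds them, for both problems and for any number of matrices. It reaches accuracy $\varepsilon$ in time polynomial in the binary length of the data and in $\log(1/\varepsilon)$. The algorithm works with explicit flags obtained by concatenating a planar network with itself. Comparing a sum over multipaths with its maximal term shows that these flags are generic in a quantitative sense, and this bounds the running time.
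\end{abstract}

\maketitle

\section{Introduction}

This paper deals with a computational question of linear algebra. Suppose that three lists of $n$ real numbers are known to be the eigenvalues of Hermitian matrices $A$, $B$ and $A+B$. How does one find $A$ and $B$?

The existence question is well understood. Horn \cite{Horn} conjectured its answer in 1962, and the conjecture was proved by Klyachko \cite{Kl1} and Knutson and Tao \cite{KT}; see \cite{MPW} for a recent account. The hive model of \cite{KT} is a linear program, so existence can be decided in polynomial time. Klyachko \cite{Kl2} also showed that the same inequalities govern the logarithms of the singular values of $A$, $B$ and $AB$.

Less is known about finding the matrices. Franks \cite{Fr} gave a randomized algorithm for the additive problem which reaches accuracy $\varepsilon$ in time polynomial in the length of the input and in $1/\varepsilon$. This is exponential in the number of digits requested. The second-order methods of \cite{AGLOW, BFGOWW} depend polynomially on $\log(1/\varepsilon)$, but their bounds grow with the common denominator of the normalized spectra, which is exponential in the length of the input. These papers leave open whether prescribed spectra can be reached in time polynomial in both quantities. For the related problem of tensor scaling there are known obstructions to such methods \cite{FR}.

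We settle the question for the Horn problem. Our main result, Theorem \ref{thm:main}, says the following.

\vskip 0.2cm

{\sl Whenever the additive or the multiplicative Horn problem has a solution, a real solution with accuracy $\varepsilon$ can be computed deterministically, in time polynomial in the binary length of the spectra and in $\log(1/\varepsilon)$.}

\vskip 0.2cm

The size and the number of the matrices are part of the input. We know of no earlier algorithm with this running time for either problem, even a randomized one.

Planar networks also appear in the work of Alekseev, Podkopaeva and Szenes \cite{APS}. They replace matrices by planar networks, and sums over multipaths by maximal terms. They then control the maxima by exchanging pieces of two multipaths. Exponentiating their weights solves the multiplicative problem up to a factor $2^{O(n^2)}$ in the singular values (cf.\ \cite{APS2}). To reach arbitrary accuracy, we study the subspaces that could obstruct a solution.

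\begin{figure}[h]
\begin{tikzpicture}[xscale=0.7,yscale=0.65]
\foreach \s in {0,1,2,3}{
 \draw (-4.5,\s) node[left]{$\s$} -- (5.5,\s) node[right]{$\s$};}
\foreach \x/\s in {-3/3,0/3,3/3,-1/2,2/2,1/1}{
 \draw (\x,\s) -- ++(1,-1);}
\draw[ultra thick,red] (-4.5,1) -- (1,1) -- (2,0) -- (5.5,0);
\draw[ultra thick,red] (-4.5,3) -- (0,3) -- (1,2) -- (2,2) -- (3,1) -- (5.5,1);
\end{tikzpicture}
\caption{The network $\Gamma$ for $n=4$. The thick multipath contributes $p_{13}z^3$.}\label{fig:net}
\end{figure}

Here is an example. Take a plane in $\CC^4$ with Pl\"ucker coordinates $p_{ab}$, and give every slanted edge in Figure \ref{fig:net} the weight $z$. Sum over the pairs of disjoint paths ending at the two lowest sinks, with the extra factor $p_{ab}$ when the sources are $a$ and $b$. The result is
\[
W(z)=p_{01}+2p_{02}\,z+(3p_{03}+p_{12})\,z^2+2p_{13}\,z^3+p_{23}\,z^4 .
\]
The middle coefficient may cancel. However, the exchange relation $p_{03}p_{12}=p_{02}p_{13}-p_{01}p_{23}$ shows that if both of its terms are large, then so is some other coefficient. Theorem \ref{thm:max} extends this to all dimensions: the whole sum is comparable to its maximal term.

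From this we deduce Theorem \ref{thm:flags}. Consider the flags obtained by concatenating copies of the network. If a subspace satisfies a set of Schubert conditions for these flags to a polynomial number of digits, then the conditions can be satisfied exactly, for any flags. The flags define a map on positive definite matrices whose fixed points solve the multiplicative problem. Theorem \ref{thm:flags} lets us apply Horn's inequalities at every wide gap in the spectrum of such a matrix. This shows that a regularized fixed point of polynomial bit size is accurate enough (Theorem \ref{thm:close}). We compute it by analytic continuation (Theorem \ref{thm:follow}).

Several ingredients come from earlier work. Our flags are the osculating flags of the rational normal curve and $W$ is the Wronskian, so Theorem \ref{thm:flags} is a quantitative form of a result of Eisenbud and Harris \cite{EH}. Wronskians are used in place of random choices in \cite{GK}. The fixed point formulation is that of Kapovich, Leeb and Millson \cite{KLM}. Arguments at wide gaps are familiar in matrix scaling \cite{CMTV}. The Earle--Hamilton theorem is applied to equations for matrices with positive real part in \cite{HRS}.

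We first recall the two Horn problems and introduce the network. Then we state the results, and we give the proofs in the last section. We have not optimized the exponents, and we do not treat the eigenvalue problem for products of unitary matrices.

\section{Additive and multiplicative Horn problems}

This section collects the two results on Horn's inequalities that we use. Throughout, $n,m\geq2$, and eigenvalues and singular values are listed in {\em increasing} order.

\subsection{The Horn cone}

Let $F$ be a complete flag $0=F_0\subset F_1\subset\dots\subset F_n=\CC^n$, and let $I=\{i_1<\dots<i_r\}\subset\{1,\dots,n\}$ with $0<r<n$. The Schubert variety $\Omega_I(F)$ consists of the $r$-dimensional subspaces $U$ with $\dim (U\cap F_{i_b})\geq b$ for all $b$. Its codimension is
\[
\codim I=\sum_{b=1}^r(n-i_b)-\binom r2 .
\]

\begin{defn}
A tuple $\bI=(I^1,\dots,I^m)$ of $r$-element subsets is {\em intersecting} if $\bigcap_j\Omega_{I^j}(F^j)\neq\emptyset$ for all flags $F^1,\dots,F^m$. The cone $\CH$ consists of the tuples $\lambda=(\lambda^1,\dots,\lambda^m)$ of real lists $\lambda^j_1\leq\dots\leq\lambda^j_n$ such that
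\begin{equation}\label{eq:horn}
\sum_{j=1}^m\sum_{i=1}^n\lambda^j_i=0,\qquad
\sum_{j=1}^m\sum_{i\in I^j}\lambda^j_i\geq0\quad\text{for every intersecting }\bI .
\end{equation}
\end{defn}

\begin{thm}[Klyachko \cite{Kl1, Kl2}; see also \cite{KLM}]\label{thm:Kl}
The following are equivalent:
\begin{itemize}
\item $\lambda\in\CH$;
\item there are Hermitian matrices $A_j$ with eigenvalues $\lambda^j_i$ and $A_1+\dots+A_m=0$;
\item there are complex matrices $M_j$ with singular values $\exp\lambda^j_i$ and $M_m\cdots M_1=1$.
\end{itemize}
\end{thm}

\subsection{The Horn recursion}

The expected dimension of $\bI$ is
\[
\edim\bI=r(n-r)-\sum_j\codim I^j .
\]
For $J=\{k_1<\dots<k_d\}\subset\{1,\dots,r\}$, put $I\circ J=\{i_{k_1}<\dots<i_{k_d}\}$. Tuples are composed term by term.

\begin{thm}[Belkale \cite{Be}; see also \cite{BVW}]\label{thm:Be}
Suppose that $\edim\bI\geq0$, and that $\edim(\bI\circ\bJ)\geq0$ for every $0<d<r$ and every intersecting tuple $\bJ$ of $d$-element subsets of $\{1,\dots,r\}$. Then $\bI$ is intersecting.
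\end{thm}

\section{Planar networks}

We need a single network $\Gamma$, the triangular network of \cite{APS}. It consists of horizontal lines at heights $0,\dots,n-1$ and of slanted edges
\[
(3t-2s,\ s)\longrightarrow(3t-2s+1,\ s-1),\qquad 1\leq t\leq s\leq n-1 .
\]
All edges point to the right. Sources and sinks are labelled by their heights (see Figure \ref{fig:net}).

Let $\Gamma(z)$ be this network with weight $z$ on the slanted edges and weight $1$ on the others. A path from source $s$ to sink $a$ is described by the indices $t$ of its slanted edges, which form a weakly increasing sequence of $s-a$ elements of $\{1,\dots,a+1\}$. The path matrix of $\Gamma(z)$ therefore has entries $\binom sa z^{s-a}$.

We identify $\CC^n$, with its standard inner product, with the coefficient vectors of polynomials of degree less than $n$. Then $\Gamma(z)$ sends $u(X)$ to $u(X+z)$. In particular, the concatenation of $j$ copies of $\Gamma(1)$ has the same matrix as $\Gamma(j)$.

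\begin{defn}\label{def:flags}
For $1\leq j\leq m$, let $F^j_a$ be the space of inputs for which this $j$-fold concatenation has zero output at the lowest $n-a$ sinks. Equivalently, $F^j_a$ consists of the polynomials divisible by $(X-j)^{n-a}$.
\end{defn}

From now on, $F^1,\dots,F^m$ denote these flags. They are defined over $\mathbb Q$, and we use the same symbols for the corresponding flags in $\R^n$.

\subsection{The maximum functionals}

Fix $0<r<n$ and put $N=r(n-r)$. By a {\em multipath} we mean a union of $r$ disjoint paths from sources of $\Gamma$ to the sinks $0,\dots,r-1$. Let $S(\alpha)$ be the set of sources of a multipath $\alpha$. Its {\em degree} is its number of slanted edges,
\[
\deg\alpha=\sum_{s\in S(\alpha)}s-\binom r2\in\{0,\dots,N\}.
\]
A multipath is determined by its sources and its slanted edges, so there are at most $2^{n^2}$ multipaths. By Lindstr\"om's lemma \cite{Li}, the number with source set $S$ is $\det\bigl(\binom sa\bigr)_{s\in S,\,0\leq a<r}$. This is a nonzero multiple of a Vandermonde determinant, so every $r$-element set $S$ occurs.

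Let $u_1,\dots,u_r\in\CC^n$, and let $p_S$ be the maximal minors of the matrix that they form. The Cauchy--Binet formula and Lindstr\"om's lemma give
\begin{equation}\label{eq:W}
W(z):=\det\Bigl(\frac{u_b^{(a)}(z)}{a!}\Bigr)_{1\leq b\leq r,\ 0\leq a<r}=\sum_\alpha p_{S(\alpha)}\,z^{\deg\alpha}.
\end{equation}
We write $\|W\|$ for the largest modulus of a coefficient of $W$. The tropical counterparts of the terms, of the coefficients and of the whole sum are
\[
w_\alpha=\log_2|p_{S(\alpha)}|,\qquad l_d=\max_{\deg\alpha=d}w_\alpha,\qquad l=\max_d l_d .
\]
They take values in $\R\cup\{-\infty\}$.

The next lemma resembles the exchange of paths in \cite{APS}. It is an Archimedean form of the exchange axiom for valuated matroids \cite{DW}.

\begin{lem}\label{lem:exchange}
Let $\alpha$ and $\alpha'$ be multipaths of the same degree $d$ with different source sets. Then there is an integer $e\neq0$ with $0\leq d\pm e\leq N$ such that
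\[
w_\alpha+w_{\alpha'}\leq l_{d+e}+l_{d-e}+\log_2n .
\]
\end{lem}

\begin{proof}
Let $S$ and $S'$ be the source sets, and pick $s\in S\setminus S'$. The Pl\"ucker relation
\[
p_Sp_{S'}=\sum_{s'\in S'\setminus S}\pm\, p_{S-s+s'}\,p_{S'-s'+s}
\]
has at most $n$ terms. Take one of largest modulus and put $e=s'-s$.
\end{proof}

\section{Main results}

We first state the two results about the network, and then the results about matrices that follow from them.

\subsection{Planar networks and Schubert conditions}

Although the terms of \eqref{eq:W} are arbitrary complex multiples of powers of $z$, the maximal multipath determines the size of the sum.

\begin{thm}\label{thm:max}
For linearly independent $u_1,\dots,u_r$, we have
\[
l-\frac{n^6}{16}-1\ \leq\ \log_2\|W\|\ \leq\ l+n^2 .
\]
In particular, $\|W\|\geq2^{-n^6}$ if the $u_b$ are orthonormal.
\end{thm}

\begin{defn}
A subspace $U\subset\CC^n$ is {\em $\delta$-near} $\Omega_I(F)$ if it has an orthonormal basis $u_1,\dots,u_r$ with $\dist(u_b,F_{i_b})\leq\delta$ for all $b$.
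\end{defn}

For the rest of the paper we fix
\[
\delta=(m+1)^{-2n^6}.
\]

\begin{thm}\label{thm:flags}
If a subspace is $\delta$-near $\Omega_{I^j}(F^j)$ for every $j$, then $\bI$ is intersecting.
\end{thm}

\subsection{Planar networks and the construction of matrices}

We identify real symmetric matrices with quadratic forms and order them in the usual way. A scalar stands for that multiple of the identity, and the norm of a matrix is its operator norm. For $x>0$ and a subspace $F\subset\R^n$ with basis matrix $E$, put
\begin{equation}\label{eq:short}
(x/F)(v)=\min_{f\in F}x(v+f),\qquad\text{that is,}\quad x/F=x-xE(E^TxE)^{-1}E^Tx .
\end{equation}

Let $0<\gamma^j_1\leq\dots\leq\gamma^j_n$ be rational numbers, and set $\gamma^j_0=0$. Define
\[
\Phi_j(x)=\sum_{a=0}^{n-1}(\gamma^j_{a+1}-\gamma^j_a)\;x/F^j_a,\qquad T=\Phi_m\circ\dots\circ\Phi_1 .
\]
Given $x$, we write $x_0=x$ and $x_j=\Phi_j(x_{j-1})$. These maps have three elementary properties.
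\begin{itemize}
\item Each $\Phi_j$ preserves the order and is homogeneous of degree one.
\item In an $x$-orthonormal basis adapted to $F^j$, the form $x/F^j_a$ is the sum of the squares of the last $n-a$ coordinates. So $\Phi_j(x)$ is diagonal in this basis, with entries $\gamma^j_1,\dots,\gamma^j_n$.
\item With $B=\prod_j\max(\gamma^j_n,1/\gamma^j_1)$, we have
\begin{equation}\label{eq:B}
B^{-1}x\leq x_j\leq Bx\qquad(0\leq j\leq m).
\end{equation}
\end{itemize}
By the second property, if $x_j=g_j^Tg_j$, then $g_jg_{j-1}^{-1}$ has singular values $(\gamma^j_i)^{1/2}$. A fixed point of $T$ would thus solve the multiplicative problem. As $T$ need not have one, we regularize it:
\[
\Psi_\tau(x)=\tau+\bigl(\tau+T(x)^{-1}\bigr)^{-1}.
\]

\begin{thm}\label{thm:follow}
For every $\tau>0$, the map $\Psi_\tau$ has a unique positive definite fixed point $x(\tau)$. For rational $0<\theta\leq1$, one can compute $x(\theta)$ to within $2^{-p}$ deterministically, in time polynomial in $p$ and in the binary lengths of $\gamma$ and $\theta$.
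\end{thm}

We say that positive forms $x$ and $x'$ are {\em $c$-close} if $e^{-c}x\leq x'\leq e^cx$. For a rational number $0<\eta<1$, put
\begin{equation}\label{eq:theta}
\omega=\frac{\eta\,\delta^2}{2^nB^{2n+2}},\qquad \theta=\frac{\eta\,\omega^n}{B^2}.
\end{equation}
The binary length of $\theta$ is polynomial in those of $\gamma$ and $\eta$.

\begin{thm}\label{thm:close}
Suppose that some $\lambda\in\CH$ satisfies $|\log\gamma^j_i-\lambda^j_i|\leq\eta$ for all $i$ and $j$. Then, for $\theta$ as in \eqref{eq:theta}, the forms $x(\theta)$ and $T(x(\theta))$ are $4mn^2\eta$-close.
\end{thm}

Together, these two theorems solve both constructive problems.

\begin{thm}\label{thm:main}
The following tasks can be carried out deterministically, in time polynomial in the binary length of the input and in $\log(1/\varepsilon)$, for $0<\varepsilon<1$.
\begin{enumerate}
\item Given positive rationals $\sigma^j_i$ with $\log\sigma\in\CH$, find rational matrices $M_j$ with $M_m\cdots M_1=1$ such that the $i$th singular value of $M_j$ lies between $e^{-\varepsilon}\sigma^j_i$ and $e^{\varepsilon}\sigma^j_i$.
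\item Given a rational point $\lambda\in\CH$, find rational symmetric matrices $A_j$ with $A_1+\dots+A_m=0$ such that the $i$th eigenvalue of $A_j$ is within $\varepsilon$ of $\lambda^j_i$.
\end{enumerate}
\end{thm}

By Theorem \ref{thm:Kl}, this covers every solvable rational instance. Repeated eigenvalues and points on the boundary of the cone are allowed.

\section{Proofs}

\subsection{Proof of Theorem \ref{thm:max}}

The upper bound follows by counting multipaths. For the lower bound, we find a degree at which the sequence $l_d$ is strongly concave, and show that a single source set dominates in that degree.

Choose $d$ maximizing $l_d+n^2d^2$. Since $N\leq n^2/4$, we have
\[
l_d\geq l-n^2N^2\geq l-n^6/16 .
\]
Since $(d+e)^2+(d-e)^2=2d^2+2e^2$, we also have
\[
l_{d+e}+l_{d-e}\leq 2l_d-2n^2\qquad(e\neq0).
\]
Let $\alpha$ be a multipath of degree $d$ with $w_\alpha=l_d$. By Lemma \ref{lem:exchange}, every multipath $\alpha'$ of degree $d$ with $S(\alpha')\neq S(\alpha)$ satisfies $w_{\alpha'}\leq l_d-2n^2+\log_2n$.

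In the coefficient of $z^d$, the multipaths with source set $S(\alpha)$ contribute a positive integer multiple of $p_{S(\alpha)}$. The others contribute, in modulus, at most
\[
2^{n^2}\cdot n\,2^{l_d-2n^2}\leq2^{l_d-1}.
\]
Hence $\|W\|\geq2^{l_d-1}$, which is the lower bound.

If the $u_b$ are orthonormal, then $\sum_S|p_S|^2=1$, so $l\geq-n/2$. It remains to note that $n/2+n^6/16+1\leq n^6$. \qed

\subsection{Proof of Theorem \ref{thm:flags}}

We first obtain the dimension count, and then apply it to smaller subspaces.

\begin{lem}\label{lem:edim}
If a subspace $U$ is $\sqrt n\,\delta$-near $\Omega_{I^j}(F^j)$ for every $j$, then $\edim\bI\geq0$.
\end{lem}

\begin{proof}
Let $W$ be the polynomial \eqref{eq:W} of an orthonormal basis of $U$. It has degree at most $N$. A different orthonormal basis changes it by a scalar of modulus one.

Fix $j$, write $I^j=\{i_1<\dots<i_r\}$, and take the basis $u_b$ given by the hypothesis for this $j$. Let $v_b$ be the orthogonal projection of $u_b$ to $F^j_{i_b}$, and let $\widetilde W$ be the polynomial of $v_1,\dots,v_r$. Since $v_b$ vanishes at $j$ to order at least $n-i_b$, the determinant in \eqref{eq:W} shows that $\widetilde W$ vanishes at $j$ to order at least $\codim I^j$.

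Replacing the $u_b$ by the $v_b$ one at a time changes each minor $p_S$ by at most $n^{3/2}\delta$ in total. The Taylor coefficients at $j$ of a monomial of degree at most $N$ are integers between $0$ and $(m+1)^N$. Therefore the first $\codim I^j$ Taylor coefficients of $W$ at $j$ have modulus at most
\[
\zeta=2^{n^2}n^{3/2}(m+1)^N\delta .
\]

Suppose that $\sum_j\codim I^j>N$. Choose integers $0\leq k_j\leq\codim I^j$ with sum $N+1$. Consider the map sending a polynomial of degree at most $N$ to its first $k_j$ Taylor coefficients at each point $j$. It is invertible, and its matrix has integer entries bounded by $(m+1)^N$. By Cramer's rule,
\[
\|W\|\leq(N+1)!\,(m+1)^{N^2}\zeta\leq(m+1)^{2N^2+N+n^2+2n}\,\delta\leq(m+1)^{n^4}\delta<2^{-n^6}.
\]
This contradicts Theorem \ref{thm:max}.
\end{proof}

Now let $U$ be as in the theorem. The lemma gives $\edim\bI\geq0$. For each $j$, let $u^j_1,\dots,u^j_r$ be the orthonormal basis given by the hypothesis, and let $G^j$ be the flag in $U$ spanned by its initial segments.

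Let $\bJ$ be an intersecting tuple of $d$-element subsets of $\{1,\dots,r\}$. Then some subspace $U'\subset U$ lies in every $\Omega_{J^j}(G^j)$. Fix $j$, and write $I^j=\{i_1<\dots<i_r\}$ and $J^j=\{k_1<\dots<k_d\}$. Since $\dim(U'\cap G^j_{k_c})\geq c$, we can successively choose orthonormal vectors $v_c\in U'\cap G^j_{k_c}$. Each has the form $\sum_{b\leq k_c}t_bu^j_b$ with $\sum|t_b|\leq\sqrt n$, so
\[
\dist\bigl(v_c,F^j_{i_{k_c}}\bigr)\leq\sqrt n\,\delta .
\]
Thus $U'$ is $\sqrt n\,\delta$-near $\Omega_{I^j\circ J^j}(F^j)$ for every $j$, and Lemma \ref{lem:edim} gives $\edim(\bI\circ\bJ)\geq0$. By Theorem \ref{thm:Be}, the tuple $\bI$ is intersecting. \qed

\subsection{Proof of Theorem \ref{thm:follow}}

The proof has three steps:
\begin{itemize}
\item we extend $x(\tau)$ holomorphically to a half-plane;
\item we bound the region in which Newton's method converges;
\item we follow $x(\tau)$ from large $\tau$ down to $\theta$.
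\end{itemize}

\subsubsection{Holomorphic extension}

Let $\Sie$ be the set of complex symmetric matrices with positive definite real part. For complex symmetric $x$ we have $\re(v^*xv)=v^*(\re x)v$. It follows that $\Sie$ is closed under inversion, and that $\re x\geq c>0$ implies $\|x^{-1}\|\leq1/c$.

The matrix formula in \eqref{eq:short} makes sense for $x\in\Sie$. Given $v\in\CC^n$, put $v'=v-E(E^TxE)^{-1}E^Txv$. Then $E^Txv'=0$, and so
\[
v^*(x/F)v=v^*xv'=v'^*xv' .
\]
Hence $\re(x/F)\geq0$. The sum defining $\Phi_j(x)$ contains the term $\gamma^j_1x$, so each $\Phi_j$, and also $T$, maps $\Sie$ holomorphically into itself. For $\re\tau>0$ and $x\in\Sie$, we obtain
\begin{equation}\label{eq:image}
\re\Psi_\tau(x)\geq\re\tau,\qquad\|\Psi_\tau(x)-\tau\|\leq1/\re\tau .
\end{equation}

We use the Earle--Hamilton theorem \cite{EaH}: if a holomorphic map sends a bounded domain into a compact subset of that domain, then it has a unique fixed point, and all sequences of iterates converge to it. By \eqref{eq:image}, this applies to $\Psi_\tau$ on the intersection of $\Sie$ with a large ball. So $\Psi_\tau$ has a unique fixed point $x(\tau)$ in $\Sie$.

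The iterates of the identity matrix are holomorphic in $\tau$ and locally uniformly bounded. Their limit $x(\tau)$ is therefore holomorphic for $\re\tau>0$, and it is real when $\tau$ is real. Put $y(\tau)=x(\tau)-\tau$. Then
\begin{equation}\label{eq:y}
\|y(\tau)\|\leq1/\re\tau .
\end{equation}

\subsubsection{Newton's method}

\begin{lem}\label{lem:newton}
There is an absolute constant $C$ with the following property. Let $\tau\geq\theta$ be real, and put $L=C\theta^{-7}$. Start at a real symmetric matrix within distance $e\leq1/L$ of $x(\tau)$. Then one Newton step for the equation $x=\Psi_\tau(x)$ gives a matrix within $Le^2$ of $x(\tau)$.
\end{lem}

\begin{proof}
Write $x=x(\tau)$ and $y=y(\tau)=(\tau+T(x)^{-1})^{-1}$. Let $\mathcal D$ be the derivative of $\Psi_\tau$ at $x$, acting on real symmetric matrices. It preserves the order, because $\Psi_\tau$ does. By the homogeneity of $T$,
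\[
\mathcal D(x)=y\,T(x)^{-1}y\leq y\leq\frac{x}{1+\tau^2},
\]
where the last step uses $x=\tau+y$ and $y\leq1/\tau$. So $\mathcal D$ has norm at most $1/(1+\tau^2)$ with respect to $\|h\|_x=\min\{t:-tx\leq h\leq tx\}$. The condition number of $x$ is at most $1+\tau^{-2}$. Returning to the operator norm, we get
\begin{equation}\label{eq:inv}
\|(1-\mathcal D)^{-1}\|\leq(1+\tau^{-2})^2\leq4\theta^{-4}.
\end{equation}

The open complex ball of radius $\theta$ about $x$ lies in $\Sie$, and on it $\|\Psi_\tau-\tau\|\leq1/\theta$. By Cauchy's estimates, the second derivative of $\Psi_\tau$ is $O(\theta^{-3})$ on the ball of radius $\theta/2$. If $C$ is large, it follows that \eqref{eq:inv} holds with $8$ in place of $4$ for the derivative at any real point within $1/L$ of $x$. Taylor's formula then bounds the error after one step by $O(\theta^{-4}\theta^{-3}e^2)$.
\end{proof}

\subsubsection{Continuation}

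Choose an integer $K\geq p$, with $K=O(p+\log(2/\theta))$, such that $2^{K/10}\geq\max(7/\theta,2L)$. Put
\[
\tau_k=\theta\Bigl(1+\frac1{2K}\Bigr)^k,\qquad y_k=y(\tau_k),\qquad k\geq0 .
\]
By \eqref{eq:y}, the function $u\mapsto y(\theta e^u)$ is bounded by $6/\theta$ on the unit disc about any real $u\geq0$. Its $K$th derivative at such a point is thus at most $6K!/\theta$ in norm. The $y_k$ are its values on a grid of step at most $1/(2K)$, so their $K$th difference satisfies
\begin{equation}\label{eq:diff}
\Bigl\|y_k-\sum_{i=1}^K(-1)^{i+1}\binom Ki y_{k+i}\Bigr\|\leq\frac{6\,K!}{\theta\,(2K)^K}\leq\frac{6\cdot2^{-K}}\theta .
\end{equation}

We compute approximations to the $y_k$ with error at most $4^{-K}$, in order of decreasing $k$. Once $\tau_k\geq4^K$, which happens from some $k=O(K^2)$ on, the zero matrix is such an approximation, by \eqref{eq:y}.

Suppose that we have approximations to $y_{k+1},\dots,y_{k+K}$. Inserting them into the sum in \eqref{eq:diff} gives $y_k$, and hence $x(\tau_k)$, with error at most $7\cdot2^{-K}/\theta\leq2^{-0.9K}$. Now make two Newton steps, each computed to within $16^{-K}$ and rounded. By Lemma \ref{lem:newton}, the error is at most $2^{-1.7K}$ after the first step, and at most $4^{-K}$ after the second. When $k$ reaches $0$, we have $x(\theta)$ to the required accuracy.

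It remains to bound the cost of one step. All arguments of $\Psi_\tau$ that occur have eigenvalues between $\theta/2$ and $2^{O(K)}$. By \eqref{eq:B}, the intermediate forms $x_j$ obey the same bounds up to the factor $B$. Each $\Phi_j$ is computed by rational linear algebra from \eqref{eq:short}, and we round its value before applying the next map. Since $\Phi_j$ is monotone and homogeneous, it takes $c$-close forms to $c$-close forms, so the relative rounding errors only add up.

Thus $\Psi_\tau$ can be evaluated to any polynomial number of digits in polynomial time. The same holds for its derivative, by difference quotients and the bound on the second derivative. By \eqref{eq:inv}, the linear system of a Newton step loses only polynomially many digits. There are $O(K^2)$ steps, which completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:close}}

For $x>0$, let $D_r(x)$ be the product of the $r$ smallest eigenvalues of $x$. It is the minimum of $\det(x|_U)$ over the $r$-dimensional subspaces $U$, the determinant being taken in a Euclidean orthonormal basis of $U$. We first show that $T$ cannot decrease $D_r$ by much when the spectrum has a wide gap at $r$.

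\begin{lem}\label{lem:gap}
Assume the hypothesis of Theorem \ref{thm:close}. Let $x>0$ have eigenvalues $\xi_1\leq\dots\leq\xi_n$, and suppose that $\xi_r\leq\omega\,\xi_{r+1}$. Then
\[
\log D_r(x)-\log D_r(T(x))\leq2mn\eta .
\]
\end{lem}

\begin{proof}
Let $U$ be spanned by the first $r$ eigenvectors of $x$. We begin by attaching a tuple $\bI$ to $U$.

Fix $j$. Let $d_a$ be the number of singular values of the orthogonal projection $F^j_a\to U$ that are at least $\sqrt{1-\delta^2}$. The min-max principle gives three facts.
\begin{enumerate}
\item The number $d_a$ is the largest dimension of a subspace of $F^j_a$ whose unit vectors are all within $\delta$ of $U$.
\item There is a $d_a$-dimensional subspace of $U$ whose unit vectors are all within $\delta$ of $F^j_a$.
\item There is a subspace $H_a\subset F^j_a$ of codimension $d_a$ whose unit vectors are all at distance at least $\delta$ from $U$.
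\end{enumerate}
By (1), we have $d_0=0$, $d_n=r$ and $d_a-d_{a-1}\in\{0,1\}$. Let $I^j=\{i_1<\dots<i_r\}$ be the set of $a$ with $d_a>d_{a-1}$. By (2), we can successively choose orthonormal vectors $u_b\in U$ within $\delta$ of $F^j_{i_b}$. So the complexification of $U$ is $\delta$-near $\Omega_{I^j}(F^j)$. This holds for every $j$, and Theorem \ref{thm:flags} shows that $\bI$ is intersecting. From \eqref{eq:horn} we get
\begin{equation}\label{eq:hornused}
\sum_j\sum_{i\in I^j}\log\gamma^j_i\geq-mn\eta .
\end{equation}

Fix $j$ again, and write $\gamma_S=\prod_{i\in S}\gamma^j_i$. Let $U_j$ be spanned by the first $r$ eigenvectors of $x_j$. Let $e_1,\dots,e_n$ be an $x_j$-orthonormal basis adapted to $F^j$. In this basis, $x_{j-1}$ is diagonal with entries $1/\gamma^j_i$. Express an $x_j$-orthonormal basis of $U_j$ in terms of the $e_i$, and let $q_S$ be the maximal minors of the resulting matrix. By the Cauchy--Binet formula,
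\begin{equation}\label{eq:CB}
\frac{D_r(x_{j-1})}{D_r(x_j)}\leq\frac{\det(x_{j-1}|_{U_j})}{\det(x_j|_{U_j})}=\sum_{|S|=r}\frac{q_S^2}{\gamma_S},\qquad\text{and}\qquad\sum_{|S|=r}q_S^2=1 .
\end{equation}
There are two kinds of terms. If $|S\cap\{1,\dots,a\}|\leq d_a$ for all $a$, then the $b$th element of $S$ is at least $i_b$ for every $b$. In this case $\gamma_S\geq\gamma_{I^j}$.

Otherwise, for some $a$, the span of $\{e_i:i\in S\}$ contains a vector $v\in H_a$ of Euclidean length one. By (3) and \eqref{eq:B},
\[
x_j(v)\geq B^{-1}x(v)\geq B^{-1}\delta^2\xi_{r+1}.
\]
Let $\pi$ be the $x_j$-orthogonal projection to $U_j$. It is also the Euclidean projection, because $U_j$ is spanned by eigenvectors of $x_j$. The $r$th eigenvalue of $x_j$ is at most $B\xi_r$, so $x_j(\pi v)\leq B\xi_r$. Now $|q_S|$ is the product of the singular values, in the metric $x_j$, of the restriction of $\pi$ to the span of $\{e_i:i\in S\}$. None of them exceeds one, and therefore
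\[
q_S^2\leq\frac{x_j(\pi v)}{x_j(v)}\leq\frac{B^2\omega}{\delta^2}.
\]
There are at most $2^n$ such terms, and each has $\gamma_S\geq B^{-2n}\gamma_{I^j}$.

By the choice of $\omega$, the first sum in \eqref{eq:CB} is thus at most $(1+\eta)/\gamma_{I^j}$. Multiplying over $j$ and using \eqref{eq:hornused} gives the bound $m\eta+mn\eta\leq2mn\eta$.
\end{proof}

Now let $x=x(\theta)$ and $\beta=2mn\eta$. Denote the eigenvalues of $T(x)$ by $t_1\leq\dots\leq t_n$. By the fixed point equation, $x$ has the same eigenvectors as $T(x)$, and its eigenvalues, in increasing order, are $\xi_i=\theta+t_i/(1+\theta t_i)$. Put
\[
\rho_i=\log\frac{\xi_i}{t_i}=\log\Bigl(\frac\theta{t_i}+\frac1{1+\theta t_i}\Bigr).
\]
We have to show that $|\rho_i|\leq2n\beta$ for all $i$. The formula for $\rho_i$ gives
\begin{equation}\label{eq:rho}
\rho_1\geq\dots\geq\rho_n,\qquad-\theta t_i\leq\rho_i\leq\theta/t_i .
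\end{equation}
Moreover, $\det T(x)=\det x\cdot\prod_{i,j}\gamma^j_i$, so the equality in \eqref{eq:horn} gives
\begin{equation}\label{eq:sum}
|\rho_1+\dots+\rho_n|\leq\beta .
\end{equation}

Suppose first that $\xi_r\leq\omega\xi_{r+1}$ for some $r$. Lemma \ref{lem:gap} says that $\rho_1+\dots+\rho_r\leq\beta$, and then $\rho_{r+1}+\dots+\rho_n\geq-2\beta$ by \eqref{eq:sum}. Monotonicity gives $-2\beta\leq\rho_{r+1}\leq\rho_r\leq\beta$. Returning to the two partial sums, we find
\[
\rho_1\leq\beta+2(r-1)\beta,\qquad\rho_n\geq-2\beta-(n-r-1)\beta,
\]
which is enough.

Suppose now that there is no such $r$. Then $t_n/t_1\leq B^2\omega^{-n}=\eta/\theta$, by \eqref{eq:B}. We apply \eqref{eq:rho} and \eqref{eq:sum} in three cases.
\begin{itemize}
\item If $t_1\geq1$, then all $\rho_i\leq\theta$, and hence all $\rho_i\geq-\beta-n\theta$.
\item If $t_n\leq1$, then all $\rho_i\geq-\theta$, and hence all $\rho_i\leq\beta+n\theta$.
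\item If $t_1<1<t_n$, then all $t_i$ lie between $\theta/\eta$ and $\eta/\theta$, and hence all $|\rho_i|\leq\eta$.
\end{itemize}
Since $\theta\leq\eta\leq\beta$, the required bound holds in each case. \qed

\subsection{Proof of Theorem \ref{thm:main}}

We may assume that $\varepsilon$ is a power of $1/2$. Both parts use the same computation. Let $\gamma$ and $\eta$ satisfy the hypothesis of Theorem \ref{thm:close}. Since $x(\theta)\geq\theta$, Theorem \ref{thm:follow} produces in polynomial time a rational form $x_0$ that is $\eta$-close to $x(\theta)$. Put $x_j=\Phi_j(x_{j-1})$. The map $T$ preserves closeness, so Theorem \ref{thm:close} shows that
\begin{equation}\label{eq:closed}
x_m\ \text{and}\ x_0\ \text{are $5mn^2\eta$-close}.
\end{equation}
The logarithms of the eigenvalues of the $x_j$ are polynomially bounded. Hence the $x_j$, their square roots and the inverses of these can be computed to any polynomial number of digits in polynomial time.

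\medskip

1. Take $\gamma^j_i=(\sigma^j_i)^2$ and $\eta=\varepsilon/(6mn^2)$. The hypothesis holds with $\lambda=2\log\sigma$. For $0\leq j<m$, compute a rational matrix $g_j$ such that $g_j^Tg_j$ is $\eta$-close to $x_j$. Put $g_m=g_0$ and
\[
M_j=g_jg_{j-1}^{-1}.
\]
Then $M_m\cdots M_1=1$. The squared singular values of $M_j$ are the eigenvalues of $g_j^Tg_j$ relative to $g_{j-1}^Tg_{j-1}$. The eigenvalues of $x_j$ relative to $x_{j-1}$ are exactly the $\gamma^j_i$. By \eqref{eq:closed} and the min-max principle, the logarithms of the two lists differ by at most $(5mn^2+2)\eta\leq\varepsilon$.

\medskip

2. Let $\Lambda=\max(1,\max|\lambda^j_i|)$ and $s=c\,\varepsilon/(mn^2\Lambda^2)$, where $c>0$ is a small absolute rational constant. Take
\[
\gamma^j_i=1+s\lambda^j_i,\qquad\eta=s^2\Lambda^2 .
\]
The hypothesis holds, because $s\lambda\in\CH$ and $|\log\gamma^j_i-s\lambda^j_i|\leq\eta$. Consider the symmetric matrices
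\[
\widehat A_j=s^{-1}\,x_0^{-1/2}(x_j-x_{j-1})\,x_0^{-1/2}.
\]
Their sum telescopes, and by \eqref{eq:closed} its norm is $O(mn^2\eta/s)=O(c\varepsilon)$.

The eigenvalues of $s^{-1}(x_j-x_{j-1})$ relative to $x_{j-1}$ are exactly the $\lambda^j_i$. Its eigenvalues relative to $x_0$ are those of $\widehat A_j$. The forms $x_{j-1}$ and $x_0$ are $2ms\Lambda$-close, so by the min-max principle the two lists differ by $O(ms\Lambda^2)=O(c\varepsilon)$.

For $j<m$, let $A_j$ be a rational symmetric matrix within $c\varepsilon/m$ of $\widehat A_j$, and put $A_m=-(A_1+\dots+A_{m-1})$. Then $\|A_j-\widehat A_j\|=O(c\varepsilon)$ for every $j$. By Weyl's inequality, the eigenvalues of $A_j$ are within $O(c\varepsilon)$ of the $\lambda^j_i$. All implied constants are absolute, so a sufficiently small $c$ completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{APS} A. Alekseev, M. Podkopaeva, A. Szenes, {\em The Horn problem and planar networks}, arXiv preprint, 2012.

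\bibitem{APS2} A. Alekseev, M. Podkopaeva, A. Szenes, {\em A symplectic proof of the Horn inequalities}, Adv. Math. 318 (2017).

\bibitem{AGLOW} Z. Allen-Zhu, A. Garg, Y. Li, R. Oliveira, A. Wigderson, {\em Operator scaling via geodesically convex optimization, invariant theory and polynomial identity testing}, STOC 2018.

\bibitem{Be} P. Belkale, {\em Geometric proofs of Horn and saturation conjectures}, J. Algebraic Geom. 15 (2006).

\bibitem{BVW} N. Berline, M. Vergne, M. Walter, {\em The Horn inequalities from a geometric point of view}, Enseign. Math. 63 (2017).

\bibitem{BFGOWW} P. B\"urgisser, C. Franks, A. Garg, R. Oliveira, M. Walter, A. Wigderson, {\em Towards a theory of non-commutative optimization: geodesic first and second order methods for moment maps and polytopes}, FOCS 2019.

\bibitem{CMTV} M. B. Cohen, A. Madry, D. Tsipras, A. Vladu, {\em Matrix scaling and balancing via box constrained Newton's method and interior point methods}, FOCS 2017.

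\bibitem{DW} A. Dress, W. Wenzel, {\em Valuated matroids}, Adv. Math. 93 (1992).

\bibitem{EaH} C. J. Earle, R. S. Hamilton, {\em A fixed point theorem for holomorphic mappings}, Proc. Sympos. Pure Math. 16 (1970).

\bibitem{EH} D. Eisenbud, J. Harris, {\em Divisors on general curves and cuspidal rational curves}, Invent. Math. 74 (1983).

\bibitem{Fr} C. Franks, {\em Operator scaling with specified marginals}, STOC 2018.

\bibitem{FR} C. Franks, P. Reichenbach, {\em Barriers for recent methods in geodesic optimization}, CCC 2021.

\bibitem{GK} V. Guruswami, S. Kopparty, {\em Explicit subspace designs}, Combinatorica 36 (2016).

\bibitem{HRS} J. W. Helton, R. Rashidi Far, R. Speicher, {\em Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints}, Int. Math. Res. Not. (2007).

\bibitem{Horn} A. Horn, {\em Eigenvalues of sums of Hermitian matrices}, Pacific J. Math. 12 (1962).

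\bibitem{KLM} M. Kapovich, B. Leeb, J. Millson, {\em Convex functions on symmetric spaces, side lengths of polygons and the stability inequalities for weighted configurations at infinity}, J. Differential Geom. 81 (2009).

\bibitem{Kl1} A. Klyachko, {\em Stable bundles, representation theory and Hermitian operators}, Selecta Math. 4 (1998).

\bibitem{Kl2} A. Klyachko, {\em Random walks on symmetric spaces and inequalities for matrix spectra}, Linear Algebra Appl. 319 (2000).

\bibitem{KT} A. Knutson, T. Tao, {\em The honeycomb model of $GL_n(\CC)$ tensor products I: proof of the saturation conjecture}, J. Amer. Math. Soc. 12 (1999).

\bibitem{Li} B. Lindstr\"om, {\em On the vector representations of induced matroids}, Bull. London Math. Soc. 5 (1973).

\bibitem{MPW} A. Moitra, A. Postnikov, D. Woodruff, {\em Honeycombs and sums of Hermitian matrices, revisited}, arXiv:2607.06710.

\end{thebibliography}

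\end{document}
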